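# Thom's problem in CP³ and the topological Thom problem in CP²

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which simply connected smooth 4-manifolds embed in $\mathbb{CP}^3$ with a given degree $d$. For odd $d\ge3$ the least possible $b_2$ is $d(d^2-4)/3+2$. We also prove that the minimal genus of a locally flat surface of degree $d\ge2$ in $\mathbb{CP}^2$ is $\lfloor d^2/4\rfloor-1$. As a by-product, topologically homology cobordant lens spaces are diffeomorphic.

## 1. Introduction

Thom's problem asks for the simplest submanifold of $\mathbb{CP}^{n+1}$ of degree $d$, meaning one homologous to a smooth hypersurface $V_d$ of that degree. All manifolds are oriented, and all surfaces are connected.

### Four-manifolds in CP³

Put $s_d=d(d^2-4)/3$. The hypersurface $V_d\subset\mathbb{CP}^3$ has $b_2=d^3-4d^2+6d-2$ and signature $-s_d$.

Ruberman, Slapar and Strle [RSS] asked for the simplest smooth simply connected 4-manifold of degree $d$. They showed that $V_d$ minimizes $b_2$ exactly when $d\le4$. Their examples have $b_2\sim 3d^3/4$, and they note that their method cannot go below about $d^3/2$. We determine all the manifolds that occur.

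**Theorem A.** *Let $d\ge1$. A closed simply connected smooth 4-manifold $M$ has a smooth embedding of degree $d$ in $\mathbb{CP}^3$ if and only if*
$$\sigma(M)=-s_d,\qquad b^+(M)\ge1,\qquad M\text{ is spin exactly when }d\text{ is even}.\tag{1}$$
*The embedding can be chosen to be surjective on $H_2$, as is required in [RSS].*

**Corollary B.**

1. *For odd $d\ge3$, the least $b_2$ in degree $d$ is $s_d+2$. It is attained by $\mathbb{CP}^2\#(s_d+1)\overline{\mathbb{CP}}{}^2$.*
2. *For $d=2m\ge4$, the connected sum of $\binom{m+1}{3}$ K3 surfaces embeds with degree $d$. These manifolds minimize $b_2$ for all $m$ if and only if the 11/8 conjecture holds for simply connected manifolds.*

For the last assertion, note that adding K3 summands to a counterexample produces one of signature $-s_d$ for some even $d$. The rest is immediate from Theorem A. Thus the embedding question is settled in every degree, but the numerical minimum in even degrees depends on the 11/8 conjecture, which we do not address.

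For $d=5$, the hypersurface has $b_2=53$, the example of [RSS] has $b_2=45$, and the minimum is $37$.

### Locally flat surfaces in CP²

Kronheimer and Mrowka solved the smooth problem [KM]. For the locally flat problem, let $X$ be a closed simply connected topological 4-manifold and let $x\in H_2(X)$ be primitive. Lee and Wilczyński [LW] proved that $dx$ is represented by a locally flat genus $g$ surface *whose complement has cyclic fundamental group* if and only if
$$b_2(X)+2g\ge|\sigma(X)-2j(d-j)x^2|\qquad(0\le j<d).\tag{2}$$
There is one further congruence condition when $g=0$ and $dx$ is characteristic.

For arbitrary surfaces, the method of Rokhlin [Ro] and Hsiang–Szczarba [HS] proves (2) when $j$ has prime power order in $\mathbb Z/d$. The prime power restriction persists in recent work [P]. In $\mathbb{CP}^2$ these results give the minimal genus when $d$ is even or a prime power. In degree 15 they give only $53\le g\le55$. We close the gap.

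**Theorem C.** *Let $X$ be a closed simply connected topological 4-manifold with $b^+(X)=1$. Let $x$ be primitive with $x^2>0$, and let $d\ge2$. The minimal genus of a locally flat surface representing $dx$ is $\lfloor d^2/4\rfloor x^2-1$. In particular, the minimal genus in degree $d$ in $\mathbb{CP}^2$ is $\lfloor d^2/4\rfloor-1$.*

The proof also gives the following. It was known for prime power order [GL] and for smooth cobordisms [FS, Ma, Ru].

**Theorem D.** *Three-dimensional lens spaces that are topologically integral homology cobordant are orientation-preservingly diffeomorphic.*

### Methods

Theorem A uses Sunukjian's strategy for 3-manifolds in 5-manifolds [S]. One takes a codimension two representative whose complement has cyclic fundamental group, finds abstract surgeries leading to the desired manifold, and performs them ambiently.

One dimension higher, the surgery discs are middle dimensional, so they intersect, as in [F, Mat, RSS]. We follow [RSS] in using Wall's theorems to find the surgery spheres. The new step removes the intersections by $p$-adic approximation over $\mathbb Z[\mathbb Z/d]$.

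Sunukjian makes the complement cyclic by adding 1-handles [S, Proposition 4.3]. Theorem C says that, in its setting, a cyclic complement costs no genus. Its proof needs a separate ingredient: a finite dimensional version of the Fintushel–Stern count of reducible connections [FS], which works without a smooth structure. The idea of discarding a definite half of an obstruction space appears in [BJ].

## 2. Proof of Theorem A

### 2.1. Necessity, and a stable embedding

Let $h$ be the hyperplane class. If $M$ has degree $d$ and $x=h|_M$, then $x^2=d$ and the normal Euler class is $dx$. Hence $w_2(M)\equiv dx$ and $3\sigma(M)=(4-d^2)d$. This gives (1).

Conversely, assume (1). The classification of indefinite unimodular forms gives a primitive $x\in H^2(M)$ with $x^2=d$ and $dx\equiv w_2(M)$:

- If $d$ is even, take $x=(1,d/2)$ in a hyperbolic summand.
- If $d=1$, take $x=(1,\dots,1)$ in a diagonal basis.
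- If $d\ge3$ is odd, write the form as a hyperbolic plane plus a diagonal form. Take $x=(2,2r)+(1,\dots,1)$ with $r=d(d^2-1)/24$.

We use three theorems of Wall [W1, W2].

- Closed simply connected smooth 4-manifolds with isomorphic forms become diffeomorphic after adding copies of $S^2\times S^2$.
- If $b^\pm\ge2$, the isometry group of a unimodular form is transitive on primitive vectors of given square and type (characteristic or not).
- If $N$ is closed, smooth, simply connected and indefinite, every isometry of the form of $N\#(S^2\times S^2)$ is induced by a diffeomorphism.

**Lemma 1.** *For some $k\ge2$, the manifold $M'=M\#k(S^2\times S^2)$ has a degree $d$ embedding with $h|_{M'}=x\oplus0$ whose exterior $C$ has $\pi_1(C)=\mathbb Z/d$ and $\pi_2(C)=0$.*

*Proof.* The complement of the Fermat hypersurface $V_d$ is a free $\mathbb Z/d$ quotient of the Milnor fibre $\{\sum z_i^d=1\}\subset\mathbb C^4$, which is 2-connected [Mi].

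Ambient surgery along a small trivial 2-disc adds an $S^2\times S^2$ summand on which $h$ vanishes. As in [S, §4], the exterior of its trace in $\mathbb{CP}^3\times I$ is obtained from the old exterior by attaching a 3-handle. Read from the other end, it is obtained from the new exterior by attaching a 4-handle. So the conditions on $\pi_1$ and $\pi_2$ persist.

After enough such surgeries, Wall's theorems give a diffeomorphism from the resulting submanifold to some $M'$ which matches $h$ with $x\oplus0$. ∎

### 2.2. Twisted intersection forms

Write $\pi=\pi_1(C)=\langle t\rangle$, with $t$ the meridian. Let $\Lambda=\mathbb Z[\pi]$, with augmentation ideal $I$, and put $\mathcal N=\sum_{g\in\pi}g$.

The boundary $P=\partial C$ is the circle bundle over $M'$ with Euler class $dx$. Since $x$ is primitive, $\pi_1(P)\cong\pi$, and the universal cover $\widetilde P$ is the circle bundle with Euler class $x$. The deck group lies in the circle action. It therefore acts trivially on $H_*(\widetilde P)$ and on $\pi_2(P)$.

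For each divisor $e>1$ of $d$, make $\mathbb Q(\zeta_e)$ a $\Lambda$-module by $t\mapsto\zeta_e$. The manifold $P$ is acyclic with these coefficients. Hence
$$H_e:=H_3(C;\mathbb Q(\zeta_e))=H_3(C,P;\mathbb Q(\zeta_e))$$
carries a nondegenerate skew-Hermitian intersection form. By the Hurewicz theorem, $H_e=\pi_3(C)\otimes_\Lambda\mathbb Q(\zeta_e)$.

**Lemma 2.** *Each $H_e$ has a totally isotropic subspace of dimension $k$.*

*Proof.* The twisted homology of $C$ vanishes in degrees at most 2, and by duality in degrees at least 4. Therefore
$$\dim H_e=-\chi(C)=b_2(M)-2+2k.$$
Also $b_2(M)\ge s_d+2\ge2$, by (1). If $e=2$ the form is symplectic, and we are done.

Let $e>2$, so $d\ge3$. We use the $G$-signature formula for the cyclic branched cover [TW]. At the place $t\mapsto\exp(2\pi ij/d)$, with $0<j<d$ and $a=2j-d$, it gives the signature of $H_e$, up to sign, as
$$\left\langle \frac{\exp(ah)}{\cosh(dh)}\Big(\frac h{\tanh h}\Big)^4,[\mathbb{CP}^3]\right\rangle=-\frac{a(3d^2-8-a^2)}6 .$$
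The absolute value increases with $|a|$ for $|a|\le d-2$. It is thus at most $s_d-2(d-2)$.

If the Witt index were less than $k$, the anisotropic part would have dimension at least $b_2(M)\ge s_d+2\ge7$. After scaling by $\zeta_e-\bar\zeta_e$, it would be a Hermitian form that is indefinite at every infinite place. Its underlying quadratic form over the real subfield would be totally indefinite of rank at least 5. Such a form is isotropic by Hasse–Minkowski, a contradiction. ∎

### 2.3. Disc systems

Let $S_i,S_i^*$ be the two factors of the $i$th summand $S^2\times S^2$ of $M'$. The bundle $P$ has a section over these punctured summands, which lifts $S_i$ to a sphere $S_i'\subset P$.

A *disc system* is a tuple $D=(D_1,\dots,D_k)$ of generically immersed proper 3-discs in $C$, with paths to the base point, such that $\partial D_i=S_i'$. Disc systems exist because $\pi_2(C)=0$. By homotopy extension, any tuple in $\pi_3(C,P)$ with boundary classes $[S_i']$ is represented by one.

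Frame $S_i'$ by the two normal directions of $S_i$ in $M'$, followed by the fibre direction. This framing extends over $D_i$ because $\pi_2(SO(3))=0$.

Let $\lambda$ and $\mu$ be Wall's intersection and self-intersection numbers [W3, §5]. They take values in $\Lambda$ and $\Lambda/\langle g+g^{-1}\rangle$ respectively, where the brackets denote the additive span. Define $\lambda(D_i,D_i)$ by pushing off along the first framing vector. Then
$$\lambda(D_j,D_i)=-\overline{\lambda(D_i,D_j)},\qquad\lambda(D_i,D_i)=\mu(D_i)-\overline{\mu(D_i)}.\tag{3}$$
The same formulas hold for immersed 3-spheres.

The image of $\lambda(D_i,D_j)$ in $\mathbb Q(\zeta_e)$ is the intersection number of the corresponding classes in $H_e$. Indeed, $S_i'$ bounds a twisted chain in the circle bundle over $S_i$. That chain misses the other boundary spheres and the pushed-off copy of $S_i'$.

**Lemma 3.** *Some disc system spans a totally isotropic subspace in every $H_e$.*

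*Proof.* Start with any disc system $D$.

*Step 1: an $I$-adic solution.* Since $\pi_2(C)=0$, the inclusion $S_i^*\times S^1\subset P\subset C$ extends over
$$(S^2\times S^1)\cup_{S^2}D^3\simeq S^3\vee S^1.$$
Its class in $H_3(C;\mathbb Z)$ is therefore represented by some $F_i\in\pi_3(C)$. With suitable orientations, the ordinary intersection numbers are $F_i\cdot D_j=\delta_{ij}$ and $F_i\cdot F_j=0$.

By (3), there are $k\times k$ matrices $A,B,E$ over $\Lambda$ with
$$\lambda(D,D)=A-A^*,\qquad\lambda(F,D)=B,\qquad\lambda(F,F)=E-E^*.$$
Here $B\equiv1$ modulo $I$. Taking $E$ upper triangular and adjusting its diagonal by integers, we also get $E\equiv0$ modulo $I$.

For a matrix $Y$ over $\Lambda$, the Gram matrix of $D+YF$ in $H_e$ is the image of $f(Y)-f(Y)^*$, where
$$f(Y)=A+YB+YEY^*.$$
Put $Y_0=0$, $f_n=f(Y_n)$ and $Y_{n+1}=Y_n-f_n$. Then
$$f_{n+1}=f_n(1-B)-f_nEY_n^*-Y_nEf_n^*+f_nEf_n^*.$$
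By induction, the entries of $f_n$ lie in $I^n$.

*Step 2: rational approximation.* Let $q>1$ be a divisor of $d$ that is a power of a prime $p$. The ideal $I$ maps into the maximal ideal of $\mathbb Z_p[\zeta_q]$. So $D+Y_nF$ converges in $(H_q\otimes\mathbb Q_p)^k$ to a totally isotropic tuple $z_q$. This tuple is linearly independent, because its pairing matrix with $F$ is the identity modulo the maximal ideal.

By Lemma 2 and Witt's extension theorem, $z_q$ is the image of a totally isotropic tuple in $H_q$ under an isometry of $H_q\otimes\mathbb Q_p$. The isometry group is unitary or symplectic, hence Zariski connected. So the Cayley transforms $(1-u)(1+u)^{-1}$ of skew-adjoint operators $u$ are $p$-adically dense in it. Each such $u$ is a limit of rational skew-adjoint operators. Thus $z_q$ is a limit of totally isotropic tuples in $H_q$.

*Step 3: clearing denominators.* Let $L$ be the image of $\pi_3(C)$ in $\bigoplus_qH_q$, summed over all prime powers $q>1$ dividing $d$. Then $L_q=L\cap H_q$ is a $\Lambda$-submodule and a full lattice in $H_q$.

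By Step 2, we can choose a single large $n$ and totally isotropic tuples $u_q\in H_q^k$ such that
$$v_q:=u_q-(D+Y_nF)\in H_q^k$$
has all its entries in $L_q\otimes\mathbb Z_p$, for every $q$. Then $m_qv_q\in L_q^k$ for some integer $m_q$ prime to $p$. Replacing $m_q$ by a multiple, assume $m_q+c_qp=1$ with $c_q\in\mathbb Z$.

The cyclotomic polynomial $\Phi_q$ has $\Phi_q(1)=p$. So $m_q+c_q\Phi_q(t)$ has augmentation 1 and acts on $H_q$ as $m_q$. Let $w$ be the product of these elements over all $q$. Then $wv_q\in L_q^k$ for each $q$. Hence some $F'\in\pi_3(C)^k$ maps to $(wv_q)_q$.

Let $w'$ be the product of the $\Phi_e(t)$ over the divisors $e>1$ of $d$ that are not prime powers. It also has augmentation 1. Set
$$D'=w'\big(w(D+Y_nF)+F'\big)\in\pi_3(C,P)^k.$$
Since $\pi$ acts trivially on $\pi_2(P)$, the tuple $D'$ has the same boundary classes as $D$. Its image in $H_q$ is $w'wu_q$. Its image in each remaining $H_e$ is zero. ∎

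### 2.4. Embedding the discs

**Lemma 4.** *There is a disc system consisting of disjoint embedded discs.*

*Proof.* Take $D$ from Lemma 3. Every nontrivial character of $\pi$ kills $\lambda(D_i,D_j)$. So $\lambda(D_i,D_j)=n_{ij}\mathcal N$ for integers $n_{ij}$, and $n_{ij}=-n_{ji}$ by (3).

For $y\in H_2(M')$, consider the preimage in $\widetilde P$ of a surface representing $y$. Since $\widetilde P$ is simply connected, the Hurewicz map onto $H_3(\widetilde P)$ is surjective. So this preimage is homologous to a sphere $T_y\in\pi_3(P)$. With suitable orientations,
$$\lambda(T_y,D_j)=(y\cdot S_j)\mathcal N,\qquad\lambda(T_y,T_{y'})=0.$$
Replace $D_i$ by $D_i-\sum_{j>i}n_{ij}T_{S_j^*}$. Now all $\lambda(D_i,D_j)$ vanish.

By (3), what remains of $\mu(D_i)$ is a mod 2 coefficient at the identity and, if $d$ is even, a mod 2 coefficient at $t^{d/2}$.

Suppose $d$ is even, and choose $y\in H_2(M)$ with $x(y)=1$. The form of $M'$ is even. By Wall's theorems, a diffeomorphism of $M'$ carries $y$ to the class $(1,y^2/2)$ in an $S^2\times S^2$ summand. So $y$ is represented by an embedded sphere.

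The preimage of this sphere in $P$ is a lens space with fundamental group $\pi$. Push it into the interior of $C$, and take its universal covering map as $T_y$. The normal bundle of the lens space in $C$ is a trivial line plus the pullback of a plane bundle of even Euler number. It therefore becomes trivial on the cover $S^3/\langle t^{d/2}\rangle=\mathbb{RP}^3$.

Perturb $T_y$ by a small generic normal field $\phi$. The double points labelled $t^{d/2}$ correspond to the antipodal pairs of zeros of the odd map
$$S^3\to\mathbb R^3,\qquad z\mapsto\phi(z)-\phi(-z).$$
Their number is odd, since the sum of three tautological line bundles on $\mathbb{RP}^3$ has $w_3\ne0$. Also $y\cdot S_j=0$ for all $j$. So tubing $D_i$ to $T_y$ changes the coefficient of $t^{d/2}$ in $\mu(D_i)$ and leaves all the $\lambda$'s zero. We can therefore remove this coefficient.

Remove the coefficient at the identity by inserting a local double point if necessary. Now all $\lambda$ and $\mu$ vanish. The Whitney trick in the 6-manifold $C$ makes the discs disjoint and embedded, keeping their boundaries fixed. ∎

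Extend each $D_i$ radially through the tubular neighbourhood of $M'$ to a disc $\Delta_i$ with $\Delta_i\cap M'=S_i$. The framing of §2.3 thickens these discs to disjoint handles $\Delta_i\times D^2$ that meet $M'$ in $S_i\times D^2$.

Ambient surgery along these handles removes the $k$ summands $S^2\times S^2$ and yields an embedded copy of $M$. It is homologous to $M'$. The class $h$ restricts to the primitive class $x$, so the embedding is surjective on $H_2$. This proves Theorem A. ∎

## 3. A signature inequality for characters of arbitrary order

For a unitary character $\alpha$, let $\sigma_\alpha$ denote the signature of the Hermitian intersection form with coefficients in the local system $\mathbb C_\alpha$. The notation of this section is independent of §2.

**Theorem 5.** *Let $W$ be a compact connected topological 4-manifold whose boundary $P$ has components $P_0,\dots,P_c$, with $c\ge0$. Let $\alpha:H_1(W)\to S^1$ be a character. Assume:*

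1. *The torsion subgroup of $H_1(P_0)$ maps onto $H_1(W)$, and $b_1(P_i)=0$ for $i\ge1$.*
2. *The intersection form of $W$ is negative semidefinite.*
3. *$H^*(P;\mathbb C_{\alpha'})=0$ for every character $\alpha':H_1(P)\to S^1$ that agrees with $\alpha$ on torsion.*

*Then $\chi(W)+\sigma_\alpha(W)\ge0$.*

We describe a space of representations as the zero set of a map that is equivariant for an involution. We then compare dimensions at its unique fixed point.

### 3.1. The representation space

Replace $(W,P)$ by a homotopy equivalent finite CW pair, keeping the notation. Arrange that each $P_i$ has one vertex $v_i$, that there are no other vertices, and that an edge $f_i$ joins $v_0$ to $v_i$ for $i\ge1$.

The fundamental group $F$ of the 1-skeleton is free on the edges other than the $f_i$. Each 2-cell $e$ has an attaching word $r_e\in F$. Let $n_l$ be the number of $l$-cells outside $P$.

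Let $G$ be the group of unit quaternions and $T\subset G$ the unit complex numbers. Write $\mathfrak g=\mathbb R\mathbf i\oplus\mathbb C\mathbf j$ for the imaginary quaternions. Choose a homomorphism $\rho_0:F\to T$ with $\rho_0^2=\alpha$. Then $\rho_0(r_e)=\pm1$.

Let $B$ be the set of homomorphisms $\rho:F\to G$ such that:

- on the edges of $P_0$ we have $\rho=\rho_0\theta$, where $\theta:H_1(P_0)\to T$ is trivial on torsion;
- for each $i\ge1$, the restriction of $\rho$ to the edges of $P_i$ is conjugate to that of $\rho_0$ by a single element of $G$.

By hypothesis 3, $\alpha$ is nontrivial on each $P_i$. So $B$ is a compact real algebraic manifold,
$$B\cong T^{b_1(P)}\times(G/T)^c\times G^{n_1-c}.$$

Put $K^l=\mathfrak g^{n_l}$, and define
$$R=\{\rho\in B:\rho(r_e)=\rho_0(r_e)\text{ for all }e\},$$
$$s:B\to K^2,\qquad s(\rho)_e=\operatorname{Im}\big(\rho(r_e)\rho_0(r_e)\big).$$
The equations for the 2-cells in $P$ hold throughout $B$. The set $R$ is compact, and near $R$ it is the zero set of $s$.

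For $\rho\in R$, the adjoint action defines a local system $\mathfrak g_\rho$ on $W$. We identify $K^*$ with the cellular cochain complex $C^*(W,P;\mathfrak g_\rho)$. Let $\delta_\rho:K^2\to K^3$ be its coboundary.

Fix a cellular diagonal approximation and a relative fundamental cycle. They give a quadratic form $\kappa_\rho$ on $K^2$ whose value on a cocycle is its cup square evaluated on $[W,P]$.

Both $\delta_\rho$ and $\kappa_\rho$ are finite expressions in operators $\operatorname{Ad}\rho(\gamma)$ with $\gamma\in\pi_1(W)$. Lifting these finitely many $\gamma$ to $F$ extends them polynomially to all $\rho\in B$.

Conjugation by $\mathbf i$ is an involution $\tau$ of $B$ and of each $K^l$, and $s,\delta,\kappa$ are equivariant. A fixed point $\rho\in R$ takes values in $T$. Then $\rho/\rho_0$ is a character of $H_1(W)$ that is trivial on the torsion of $H_1(P_0)$. By hypothesis 1,
$$R^\tau=\{\rho_0\}.\tag{4}$$

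### 3.2. Three lemmas

The first lemma replaces the Bianchi and Chern–Weil identities.

**Lemma 6.** *For every $\epsilon>0$ there is a neighbourhood of $R$ in $B$ on which*
$$|\delta_\rho s(\rho)|\le\epsilon|s(\rho)|,\qquad|\kappa_\rho(s(\rho))|\le\epsilon|s(\rho)|^2.$$

*Proof.* The set where one of the inequalities fails is semialgebraic. Suppose its closure meets $R$. The curve selection lemma [Mi, §3] gives an analytic arc $\rho(t)$ in $B$ with $\rho(0)\in R$ that lies in this set for small $t>0$. Write
$$s(\rho(t))=t^n\eta+O(t^{n+1}),\qquad\eta\ne0,\quad n\ge1.$$
To reach a contradiction, it suffices to prove $\delta_{\rho(0)}\eta=0$ and $\kappa_{\rho(0)}(\eta)=0$.

Let $A=\mathbb R[t]/(t^n)$. Modulo $t^n$, the adjoint action of $\rho(t)$ factors through $\pi_1(W)$. It defines a local system $\mathfrak g_A=\mathfrak g\otimes A$ with an invariant $A$-bilinear inner product.

For $r$ in $J=\ker(F\to\pi_1W)$, write
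$$\rho(t)(r)\,\rho_0(r)\equiv1+t^n\psi(r)\pmod{t^{2n}},\qquad\psi(r)\in\mathfrak g_A.$$
The map $\psi$ is additive and equivariant under conjugation. So it is a module homomorphism on $J^{ab}$, which is the module of cellular 1-cycles in the universal cover of $W$.

Composing $\psi$ with the boundary map on 2-chains gives a cochain $\tilde\eta(e)=\psi(r_e)$. It is a cocycle because $\partial^2=0$. It vanishes on $P$ and reduces to $\eta$ modulo $t$. In particular $\delta_{\rho(0)}\eta=0$.

The logarithmic derivative $a=\dot\rho\rho^{-1}$ is a crossed homomorphism on $F$. Modulo $t^n$ it is an absolute 1-cochain with coefficients in $\mathfrak g_A$, and
$$(\delta a)(e)=a(r_e)=nt^{n-1}\tilde\eta(e).$$
Thus $nt^{n-1}\tilde\eta$ is zero in $H^2(W;\mathfrak g_A)$.

Taking the cup product with the relative class $[\tilde\eta]$ gives
$$nt^{n-1}\langle\tilde\eta\cup\tilde\eta,[W,P]\rangle=0\quad\text{in }A.$$
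So the constant term of $\langle\tilde\eta\cup\tilde\eta,[W,P]\rangle$ vanishes. That constant term is $\kappa_{\rho(0)}(\eta)$. ∎

Define a quadratic form on $K^2\oplus K^3$ by
$$Q_\rho(u,v)=\kappa_\rho(u)+2\langle\delta_\rho u,v\rangle.$$
A complement of $\ker\delta_\rho$ in $K^2$, together with $\operatorname{im}\delta_\rho$, spans a hyperbolic subspace. Splitting it off gives
$$Q_\rho\cong\kappa_\rho|_{\ker\delta_\rho}\ \perp\ (\text{hyperbolic of rank }2\operatorname{rk}\delta_\rho)\ \perp\ 0.\tag{5}$$

**Lemma 7.** *The rank of $Q_\rho$ is constant on $R$.*

*Proof.* On $P$, the system $\mathfrak g_\rho$ is $\mathbb R\oplus\mathbb C_{\alpha'}$ with $\alpha'$ as in hypothesis 3. So $H^*(P;\mathfrak g_\rho)\cong H^*(P;\mathbb R)$.

Put $h_l=\dim H^l(W,P;\mathfrak g_\rho)$. By duality, $\dim H^l(W;\mathfrak g_\rho)=h_{4-l}$. Also by duality, the rank $r$ of $\kappa_\rho$ on cocycles equals the rank of $H^2(W,P;\mathfrak g_\rho)\to H^2(W;\mathfrak g_\rho)$. The exact sequence of the pair gives
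$$h_4-b_0(P)+h_1-h_3+b_1(P)-h_2+r=0.$$
Hence
$$r=\chi(K^*)+b_0(P)-b_1(P)+2(h_3-h_4).$$
On the other hand,
$$\operatorname{rk}\delta_\rho=\sum_{l\ge3}(-1)^{l-3}\dim K^l-(h_3-h_4).$$
By (5), the rank of $Q_\rho$ is $r+2\operatorname{rk}\delta_\rho$, which is independent of $\rho$. ∎

The last lemma is a standard Borsuk–Ulam argument.

**Lemma 8.** *Let $\tau$ act smoothly as an involution on a connected manifold $N$ without boundary, and linearly on a finite dimensional real vector space $V$. Let $\Psi:N\to V$ be smooth and equivariant, with compact zero set. Suppose that $\Psi$ has exactly one fixed zero $p$, and that $d\Psi_p$ is an isomorphism between the $+1$ eigenspaces. Then $\dim N\le\dim V$.*

*Proof.* Suppose $m=\dim N-\dim V>0$. In an equivariant chart at $p$, add to $\Psi$ an invariant bump function times a linear map between the $-1$ eigenspaces. Choose the linear map so that the derivative at $p$ becomes surjective. This does not change $\Psi$ on the fixed set.

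All other zeros lie in the free part. A further compactly supported equivariant perturbation there makes $\Psi$ transverse to zero. The zero set is now a closed $m$-manifold on which $\tau$ has exactly one fixed point.

Remove an invariant ball around that point and divide by $\tau$. The result is a compact manifold with boundary $\mathbb{RP}^{m-1}$ over which the class $w$ of the standard double cover extends. This contradicts $\langle w^{m-1},[\mathbb{RP}^{m-1}]\rangle\ne0$. ∎

### 3.3. Proof of Theorem 5

By Lemma 7 and compactness, there is $\epsilon>0$ such that for $\rho\in R$ all nonzero eigenvalues of $Q_\rho$ have absolute value greater than $\epsilon$. Choose an invariant open neighbourhood $U$ of $R$ on which:

- $-\epsilon$ is never an eigenvalue of $Q_\rho$;
- the zero set of $s$ is $R$;
- the inequalities of Lemma 6 hold with constant $\epsilon/4$.

The eigenspaces of $Q_\rho$ with eigenvalue less than $-\epsilon$ form a smooth equivariant vector bundle $N\to U$. Define
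$$\Psi:N\to K^2,\qquad\Psi(\rho,u,v)=s(\rho)-u.$$

At a zero of $\Psi$ we have $u=s(\rho)$, and so
$$\epsilon(|u|^2+|v|^2)\le|Q_\rho(u,v)|\le\tfrac\epsilon4|u|^2+\tfrac\epsilon2|u||v|.$$
This forces $u=v=0$. The zero set of $\Psi$ is therefore the compact set $R\times0$. By (4), its only fixed point is $p=(\rho_0,0)$.

At $\rho_0$ we have $\mathfrak g_{\rho_0}=\mathbb R\oplus\mathbb C_\alpha$, with $\tau$ acting on the summands by $+1$ and $-1$. Write $K^l_\pm$ and $N_\pm$ for the corresponding parts of $K^l$ and of the fibre $N_{\rho_0}$. Formula (5) applies to each part.

*The $+1$ part.* The invariant tangent space of $B$ at $\rho_0$ is
$$\mathcal A=\{a\in C^1(W;\mathbb R):(\delta a)|_P=0,\ a(f_i)=0\text{ for all }i\}.$$
On $\mathcal A\oplus N_+$, the derivative of $\Psi$ is $(a,u,v)\mapsto\delta a-u$.

The space $\delta\mathcal A$ consists of the relative cocycles that are absolute coboundaries. By duality, it is the radical of $\kappa_{\rho_0}$ on the cocycles in $K^2_+$.

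If $u=\delta a$, it follows that $Q_{\rho_0}(u,v)=0$, and hence $u=v=0$. Then $a$ is a cocycle vanishing on the $f_i$. Hypothesis 1 gives $H^1(W;\mathbb R)=0$, so $a=0$. The derivative is therefore injective.

By hypothesis 2 and (5), $\dim N_+$ equals the codimension of $\delta\mathcal A$ in $K_+^2$. So the derivative is an isomorphism on the $+1$ eigenspaces.

*The $-1$ part.* The anti-invariant tangent space of $B$ has real dimension $2c+2(n_1-c)=\dim K^1_-$. Lemma 8, applied to the component of $N$ containing $p$, gives
$$\dim K^1_-+\dim N_-\le\dim K^2_-.\tag{6}$$

From now on use complex dimensions. Put $\beta_l=\dim H^l(W,P;\mathbb C_\alpha)$. Since $P$ is $\mathbb C_\alpha$-acyclic, the twisted intersection form is nondegenerate. Let $\beta^\pm$ be its positive and negative indices. Let $r_l$ be the rank of the coboundary on $K^l_-$.

Since $K^0=0$, and by (5),
$$\dim K^1_-=\beta_1+r_1,\qquad\dim N_-=\beta^-+r_2,\qquad\dim K^2_-=r_1+\beta^++\beta^-+r_2.$$
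So (6) says that $\beta_1\le\beta^+$.

Duality and the acyclicity of $P$ give $\beta_0=\beta_4=0$ and $\beta_3=\beta_1$. Hence
$$\chi(W)+\sigma_\alpha(W)=2(\beta^+-\beta_1)\ge0.\qquad∎$$

## 4. Proofs of Theorems C and D

**Proof of Theorem C.** Let $\Sigma$ be a locally flat surface of genus $g$ representing $dx$. It has a normal bundle [FQ, §9.3]. Its exterior $W$ has $\chi(W)=b_2(X)+2g$, and $H_1(W)=\mathbb Z/d$ is generated by the meridian. Put $j=\lfloor d/2\rfloor$, and let $\alpha$ send the meridian to $\exp(2\pi ij/d)\ne1$.

We check the hypotheses of Theorem 5.

1. The boundary is a circle bundle with nonzero Euler number, so the meridian is torsion in $H_1(\partial W)$.
2. The group $H_2(W)$ maps into $x^\perp$, which is negative definite because $b^+(X)=1$ and $x^2>0$.
3. Each $\alpha'$ is nontrivial on the circle fibre. So the fibre is $\mathbb C_{\alpha'}$-acyclic, and hence so is $\partial W$.

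The $G$-signature formula [Ro] holds for locally flat surfaces [W3, §14B; LW]. It gives
$$\sigma_\alpha(W)=\sigma(X)-2j(d-j)x^2.$$
Since $b_2(X)+\sigma(X)=2$ and $j(d-j)=\lfloor d^2/4\rfloor$, Theorem 5 yields
$$g\ge\lfloor d^2/4\rfloor x^2-1.$$

This value of $g$ satisfies (2), so it is attained by the theorem of Lee and Wilczyński. Their extra congruence does not arise: $g=0$ forces $d=2$ and $x^2=1$, and then $2x$ is not characteristic. ∎

**Proof of Theorem D.** Let $W$ be a topological homology cobordism between lens spaces $L$ and $L'$, and let $\alpha$ be a nontrivial character of $H_1(W)$. Both $W$ and $-W$ satisfy the hypotheses of Theorem 5, and $\chi(W)=0$. Hence $\sigma_\alpha(W)=0=\sigma(W)$.

For characters of finite order, $\sigma_\alpha(W)-\sigma(W)$ computes the difference of the $\rho$-invariants of the two ends, also when $W$ is only topological [W3, §14B]. So all the $\rho$-invariants of $L$ and $L'$ agree under the identification of fundamental groups given by $H_1(W)$. By the theorem of Atiyah, Bott and Milnor [AB, §7], these invariants determine a lens space up to orientation-preserving isometry. ∎
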